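# Free p-adic actions on compact Euclidean neighbourhood retracts

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct a free action of the $p$-adic integers $\mathbb Z_p$ on a compact, locally contractible metric space of dimension at most 4, with orbit space of dimension at most 6. Thus the Hilbert–Smith statement fails for Euclidean neighbourhood retracts, even for free actions with finite-dimensional orbit space. We deduce that a connected finite complex is homotopy equivalent to a compact Euclidean neighbourhood retract with a free $\mathbb Z_p$-action exactly when its Euler characteristic is zero. We also disprove Ageev's conjecture on Menger compacta and the finite-dimensional case of the Baum–Dąbrowski–Hajac conjecture.

## 1. Introduction

A *Euclidean neighbourhood retract* (ENR) is a retract of an open subset of some $\mathbb R^d$. Equivalently, it is a locally compact, locally contractible, finite-dimensional separable metric space [Do, IV.8]. A *compactum* is a compact metric space.

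### Previous results

The Hilbert–Smith conjecture says that $\mathbb Z_p$ cannot act faithfully on a connected manifold. Pardon [P] proved it in dimension 3, and a 2026 preprint of OpenAI [O] gives a proof in all dimensions. We do not use these results.

One long-standing line of attack aimed to exclude free actions using local contractibility alone.

- Ageev [A] conjectured that for $m>n$ there is no equivariant map $\mu^m\to\mu^n$ between Menger compacta with free actions of a nontrivial zero-dimensional compact group. He showed that this would rule out free $\mathbb Z_p$-actions with finite-dimensional orbit space on compact absolute neighbourhood retracts.
- Baum, L. Dąbrowski and Hajac [BDH] conjectured that there is no equivariant map $X*G\to X$ when a nontrivial compact group $G$ acts freely on a compact space $X$. Chirvasitu, L. Dąbrowski and Tobolski [CDT] showed that the finite-dimensional case of this conjecture would complete Ageev's argument.
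- Edwards's Free-Set Z-Set Conjecture [Ed] implies that no infinite metrizable profinite group acts freely on a nonempty ENR.

In the other direction, Dranishnikov [Dr] constructed free $\mathbb Z_p$-actions on $\mu^n$ with $n$-dimensional orbit space. The space $\mu^n$ is locally $(n-1)$-connected, which is one degree short of being an ENR. Recently Chirvasitu and A. Dąbrowski [CD] disproved the general conjecture of [BDH] using infinite products such as $(S^3)^{\mathbb N}$. Those spaces are neither finite-dimensional nor locally contractible, so they leave the three problems above open.

### New results

Throughout, $G$ is a metrizable profinite group of cohomological dimension at most 1. Examples are $\mathbb Z_p$, $\widehat{\mathbb Z}$, and finitely generated free pro-$p$ or free profinite groups.

**Theorem A.** *The group $G$ acts freely on a compact ENR $M$ homotopy equivalent to the circle, with*
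$$\dim M\le 4,\qquad \dim M/G\le 6.$$
*The action lifts to a free action on the universal cover $E$, which is a contractible ENR.*

**Theorem B.** *Let $G$ be infinite. A connected finite complex $K$ is homotopy equivalent to a compact ENR with a free $G$-action if and only if $\chi(K)=0$.*

**Theorem C.**

1. *Let $G$ act freely on $\mu^m$ and $\mu^n$, where $n\ge5$ and $\dim\mu^m/G<\infty$. Then there is an equivariant map $\mu^m\to\mu^n$. Hence Ageev's conjecture fails for all $m>n\ge5$.*
2. *There is an equivariant map $M*G\to M$. There is also a nonempty free $G$-compactum $Z$ of dimension at most 3 with an equivariant map $Z*G\to Z$.*

### Outline

We construct free $G$-compacta $X_r$, indexed by dyadic rationals, with compatible equivariant maps $X_r\to X_{r'}$ for $r<r'$. Each $X_r$ is locally 4-connected, while each limit $\varprojlim_{r\downarrow s}X_r$ has dimension at most 3. The space $E$ is the union of these limits over all real $s$, and it carries a forward flow. A small subset of $E$ flows into a level of dimension at most 3 and then maps into some $X_r$, where it contracts.

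To obtain a densely ordered family, we need a class of dimension-lowering maps that can be factored repeatedly within the class. These are the *thin* maps of §3. The factorization, Proposition 5, is the main step.

Lemma 4 adapts the Edwards–Walsh resolution [Wa]. The gap of two between the dimensions of a space and of its $p$-adic quotient goes back to Raymond and Williams [RW]. The vanishing of profinite cohomology above degree two is also used in [CD].

## 2. Equivariant complexes

We use the hypothesis on $G$ only through the following fact [S, I.3]. For every open subgroup $H$ and every discrete $H$-module $N$,
$$H^i(H;N)=0\ \text{ for } i\ge3,\qquad H^2(H;N)=0\ \text{ if $N$ is torsion}. \tag{1}$$
The letter $\Gamma$ always denotes a quotient of $G$ by an open normal subgroup. An $m$-connected space is nonempty by convention.

A *$G$-complex* is a nonempty finite simplicial complex on which $G$ acts simplicially through some $\Gamma$, with $\Gamma$ acting freely on the underlying space. Subdivision means iterated barycentric subdivision. The *carrier* of a point is the smallest closed simplex containing it.

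A $G$-map $f:Y\to B$ of $G$-complexes is *combinatorial* if it sends the interior of each simplex $y$ into the interior of a simplex $c(y)$. We then call $Y$ a complex *over* $B$ and write $Y_\sigma$ for the subcomplex $f^{-1}(\sigma)$. We use three elementary facts.

- Simplicial $G$-maps, the identity map from a subdivision, and composites of combinatorial maps are combinatorial.
- Every equivariant order-preserving function $c$ on simplices comes from a combinatorial map. Send barycentres to barycentres and extend linearly.
- A combinatorial map $f$ has an equivariant simplicial approximation $\bar f$ with $\bar f(Y_\sigma)\subset\sigma$. Send each vertex $v$, equivariantly, to a vertex of $c(v)$.

**Lemma 1.** *Let $\pi:Y\to B$ be combinatorial with every $Y_\sigma$ $(m-1)$-connected. Let $Z$ be a free $G$-compactum with $\dim Z/G\le m$, and let $S\subset Z$ be closed and invariant. Suppose $a:S\to Y$ and $b:Z\to B$ are $G$-maps with $\pi a=b|_S$. Then $a$ extends to a $G$-map $a':Z\to Y$ such that $\pi a'(z)$ lies in the carrier of $b(z)$ for all $z$.*

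*Proof.* Treat the orbits of simplices $\sigma$ in order of dimension. We must extend a partially defined $G_\sigma$-map $b^{-1}(\sigma)\to Y_\sigma$ from a closed invariant subset.

Since $G$ acts on $Y$ through a finite quotient, such maps are sections of a locally trivial bundle with fibre $Y_\sigma$. Its base is $b^{-1}(\sigma)/G_\sigma$, which has dimension at most $m$. An $(m-1)$-connected polyhedron is an absolute extensor for compacta of dimension at most $m$ [Hu]. So the section extends, over one closed trivializing set at a time. Translate the extension by $G$. ∎

Applying the lemma to $G\times Z$ gives its non-equivariant version. Applying that version to discs gives:

$(\ast)$ *If every $Y_\sigma$ is 2-connected, then so is the preimage of every 2-connected subcomplex of $B$.*

**Building complexes over $B$.** Suppose $G$ acts on $B$ through $\Gamma$. We build free $\Gamma$-complexes over $B$ by treating the orbits of simplices $\tau$ in order of dimension. To the part already built over $\partial\tau$ we attach finitely many free $\Gamma_\tau$-orbits of cells. We put $c(y)=\tau$ on the new simplices and translate by $\Gamma$.

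To stay simplicial, "attaching a $j$-cell" means attaching the simplicial mapping cone of a simplicial map from a triangulated $S^{j-1}$. Relative to the old complex, this has the homotopy type and chain homotopy type of an ordinary cell attachment. The new simplices have dimension at most $j$.

A *resolution* is a combinatorial map $\widehat B\to B$ with $\dim\widehat B\le5$ and every $\widehat B_\sigma$ 4-connected. By successively killing $\pi_0,\dots,\pi_4$ in the procedure above, we obtain resolutions whose point stabilizers lie in any given open subgroup of $G$. A subdivision of a resolution is again a resolution.

## 3. Thin maps

### Modules over a complex

A *$B$-module* $N$ is a covariant functor $\sigma\mapsto N(\sigma)$ from the simplices of $B$ to abelian groups, with a compatible $G$-action $N(\sigma)\to N(g\sigma)$ in which every element has open stabilizer. These form a Grothendieck abelian category. We write $[\,\cdot\,,\cdot\,]$ for morphisms in its derived category $\mathcal D(B)$. Complexes are graded homologically, and $N[j]$ is $N$ placed in degree $j$. A discrete $G$-module is regarded as a constant $B$-module.

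A *cell module* is a finitely generated free abelian group $P=\bigoplus_\tau P_\tau$, graded by the simplices of $B$, with a continuous $G$-action satisfying $gP_\tau=P_{g\tau}$. For a subcomplex $D$ put
$$P(D)=\bigoplus_{\tau\subset D}P_\tau .$$
This makes $P$ a $B$-module. A *cellular complex* is a bounded complex $L$ of cell modules. We write $\dim L\le3$ if $L_j=0$ for $j>3$. Negative degrees are allowed.

If $Y$ lies over $B$, its simplicial chains form a cellular complex $C_*(Y)$, with value $C_*(Y_\sigma)$ at $\sigma$ and augmentation $\varepsilon:C_*(Y)\to\mathbb Z$. More generally, a cellular complex $L$ over $Y$ can be *regraded* over $B$ by setting $L(\sigma)=L(Y_\sigma)$. Regrading preserves chain maps, chain homotopies and maps to constant modules.

Let $F$ be the $G$-module of locally constant functions $G\to\mathbb Z$, and let $J=F/\mathbb Z$. The sequence
$$0\to\mathbb Z\xrightarrow{\ \eta\ }F\to F\otimes J\to J\otimes J\to0$$
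is exact and split over $\mathbb Z$. Its middle map is $F\to J=\mathbb Z\otimes J\subset F\otimes J$. Let $I$ be the complex formed by the last three terms, in degrees $0,-1,-2$. Using only functions on $\Gamma$ gives a finitely generated subcomplex $I^\Gamma$, which also resolves $\mathbb Z$. We have $I=\bigcup_\Gamma I^\Gamma$. In $\mathcal D(B)$ we identify $Q$ with $Q\otimes I$ by means of $\eta$.

Let $E\Gamma$ be the standard contractible free $\Gamma$-CW complex whose set of $i$-cells is $\Gamma^{i+1}$.

**Lemma 2.** *Let $L$ be a cellular complex, $Q$ a bounded complex of $B$-modules, and $N$ a $B$-module.*

(a) *$[L,Q]$ is the group of homotopy classes of chain maps $L\to Q\otimes I$.*

(b) *Suppose $\dim L\le3$. If $H_j(Q)=0$ for all $j\le5$, then $[L,Q]=0$. If $N$ is torsion, then $[L,N[5]]=0$.*

(c) *Naturally in $L$,*
$$[L,N[j]]=\varinjlim_\Gamma H^j\operatorname{Hom}\big(L\otimes C_*(E\Gamma),N\big).$$

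*Proof.* Evaluation at $\tau$ is an exact functor to discrete $G_\tau$-modules, and it has an exact left adjoint. A cell module $P$ is the sum of the values of these adjoints on the $P_\tau$, for one $\tau$ in each orbit. Hence
$$\operatorname{Ext}^i(P,N)=\bigoplus_{\tau\in B/G}H^i\big(G_\tau;\operatorname{Hom}_{\mathbb Z}(P_\tau,N(\tau))\big).$$
Part (b) follows from (1), by filtering $L$ by its terms and $Q$ by its homology.

For any discrete $G_\tau$-module $\Lambda$, the modules $\Lambda\otimes F$ and $\Lambda\otimes F\otimes J$ are coinduced, hence acyclic. Dimension shifting gives
$$H^i(G_\tau;\Lambda\otimes J\otimes J)=H^{i+2}(G_\tau;\Lambda)=0\qquad(i\ge1).$$
So cell modules have no higher Ext into the terms of $Q\otimes I$. This proves (a).

In the same way, $[L,N[j]]$ can be computed from the standard resolution of $N$, whose $i$-th term is $N\otimes F^{\otimes(i+1)}$. Since
$$\operatorname{Hom}(P,N\otimes F^{\otimes(i+1)})=\varinjlim_\Gamma\operatorname{Hom}(P\otimes C_i(E\Gamma),N),$$
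this gives (c). ∎

### Definition and properties

Let $L_\Gamma(B)$ be the subcomplex of $C_*(B)\otimes I^\Gamma$ consisting of all terms of degree at most 3. It is a cellular complex over $B$, and it has the chain map $e=\varepsilon\otimes1:L_\Gamma(B)\to I$.

**Definition.** A combinatorial map $A\to B$ is *thin* if, for some $\Gamma$, there is a chain map of $B$-modules
$$\theta:C_*(A)\to L_\Gamma(B)\qquad\text{with}\qquad e\theta=\eta\varepsilon .$$
We call $\theta$ a *witness*. A map is *doubly thin* if it is a composite of two thin maps.

**Lemma 3.** *Let $f:A\to B$ be thin.*

(a) *If $g:A'\to A$ is combinatorial, then $fg$ is thin. In particular, $f$ stays thin when $A$ is subdivided.*

(b) *If $B$ lies over $B'$, then $\bar f_\#:C_*(A)\to C_*(B)$ factors in $\mathcal D(B')$ through a cellular complex of dimension at most 3.*

(c) *For every subcomplex $D\subset B$ and every $q\ge4$, the map $f^*:H^q(B,D;\mathbb Z)\to H^q(A,f^{-1}D;\mathbb Z)$ is zero.*

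*Proof.* For (a), use the witness $\theta\bar g_\#$.

Since simplices are acyclic, $\varepsilon\otimes1:C_*(B)\otimes I\to I$ is a quasi-isomorphism of complexes of $B$-modules. The maps $\theta$ and $\bar f_\#\otimes\eta$ have the same composite with it. By Lemma 2(a), they are chain homotopic over $B$ as maps into $C_*(B)\otimes I$. Regrading gives (b).

The homotopy respects carriers, so it passes to relative chains. Compose with the non-equivariant chain retraction $I\to\mathbb Z$ given by evaluation at $1\in G$. This shows that, on relative chains, $\bar f_\#$ is homotopic to a map vanishing in degrees above 3. This gives (c). ∎

**Lemma 4.** *Suppose $G$ acts on the $G$-complex $Y$ through $\Gamma$. There is a thin map $Y'\to Y$, with witness $\theta:C_*(Y')\to L_\Gamma(Y)$, such that:*

- *every $Y'_\tau$ is 2-connected;*
- *the mapping cone $R$ of $\theta$ satisfies $H_j(R(D))=0$ for all $j\le5$ and all subcomplexes $D\subset Y$.*

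*Proof.* Put $L=L_\Gamma(Y)$. For a simplex $\tau$, the complex $L(\tau)$ has $H_0=\mathbb Z$, detected by $e$. Its $H_3$ is its finitely generated group of 3-cycles. All its other homology vanishes.

We build $Y'$ and $\theta$ together by the procedure of §2. The map $\theta$ extends over a new cell whenever it sends the attaching cycle to a boundary. We then extend it equivariantly over the free orbit of that cell. Over $\tau$ we take five steps.

1. Add an orbit of vertices, sent to $w\otimes1$ for a vertex $w$ of $\tau$.
2. Attach cells of dimensions 1, 2 and 3 to make $Y'_\tau$ 2-connected. The map $\theta$ extends because $L(\tau)$ has no reduced homology below degree 3.
3. Attach 3-cells trivially and send them to generators of $H_3(L(\tau))$.
4. Attach 4-cells to kill the kernel of $\pi_3(Y'_\tau)=H_3(Y'_\tau)\to H_3(L(\tau))$.
5. Attach 5-cells to kill $H_4(Y'_\tau)$. This is possible because $\pi_4\to H_4$ is onto for a 2-connected complex. The map $\theta$ extends because $L_4=0$.

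Each step needs finitely many orbits. The identity $e\theta=\eta\varepsilon$ is a condition on vertices only. It persists because $e\theta$ agrees on the two ends of every edge.

Now $\theta$ is an isomorphism on $H_j(Y'_\tau)$ for $j\le4$, and $H_5(L(\tau))=0$. Hence $H_j(R(\tau))=0$ for $j\le5$.

For general $D$, write $D=D'\cup\tau$ with $\tau$ a maximal simplex and $D'\cap\tau=\partial\tau$. The claim follows by induction on the number of simplices, using
$$0\to R(\partial\tau)\to R(D')\oplus R(\tau)\to R(D)\to0 .\qquad∎$$

## 4. Factoring a doubly thin map

**Proposition 5.** *Let $\varphi:A\to B$ be doubly thin and let $\pi_B:\widehat B\to B$ be a resolution. There is a doubly thin map $\beta:K\to\widehat B$ with the following property.*

*Replace $K$ by any subdivision, and let $U\le G$ be any open subgroup. Then there are a resolution $\pi_A:\widehat A\to A$ with stabilizers in $U$ and a doubly thin map $\alpha:\widehat A\to K$ such that, for all $x\in\widehat A$,*
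$$\pi_B\beta\alpha(x)\ \text{ lies in the carrier of }\ \varphi\pi_A(x).$$

*Proof.* Write $\varphi$ as a composite of thin maps $A\xrightarrow{f}A'\to B$. Let $\theta:C_*(A')\to L$ be a witness for the second map. Then $\dim L\le3$, and in $\mathcal D(B)$ we have $e\in[L,\mathbb Z]$ with $e\theta=\varepsilon$.

Call a complex $Y$ over $B$ *admissible* if every $Y_\sigma$ is 2-connected and there is a morphism
$$\lambda\in[L,C_*(Y)]\qquad\text{with}\qquad\varepsilon\lambda=e .$$

**Step 1. $\widehat B$ is admissible, and subdivisions of admissible complexes are admissible.**

The cone of $\varepsilon:C_*(\widehat B)\to\mathbb Z$ has no homology in degrees at most 5. So $e$ lifts, by Lemma 2(b). For the second claim, compose $\lambda$ with the subdivision chain map.

**Step 2. Every admissible $Y$ receives a thin map from an admissible $Y'$.**

By Lemma 2(a), represent $\lambda$ by a chain map $\tilde\lambda:L\to C_*(Y)\otimes I$. The complex $L$ is finitely generated and vanishes above degree 3. So the image of $\tilde\lambda$ lies in $L'=L_\Gamma(Y)$ for some $\Gamma$ through which $G$ acts on $Y$. Writing $e':L'\to I$ for $\varepsilon\otimes1$, we have $e'\tilde\lambda=e$ in $\mathcal D(B)$.

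Take $Y'\to Y$ and $\theta':C_*(Y')\to L'$ from Lemma 4. Every $Y'_\sigma$, for $\sigma$ a simplex of $B$, is 2-connected by $(\ast)$. Regraded over $B$, the cone of $\theta'$ has no homology in degrees at most 5. Lemma 2(b) therefore gives $\lambda'\in[L,C_*(Y')]$ with $\theta'\lambda'=\tilde\lambda$. Then
$$\varepsilon\lambda'=e'\theta'\lambda'=e'\tilde\lambda=e .$$

**Step 3. If $Y$ is admissible, there are a resolution $\widehat A\to A$ with stabilizers in $U$ and a simplicial $G$-map $\widehat A\to Y$ sending $\widehat A_\sigma$ into $Y_\sigma$ for every simplex $\sigma$ of $B$.**

*A chain map.* Represent $\lambda\theta$ by a chain map $C_*(A')\to C_*(Y)\otimes I^\Gamma$, where $G$ acts on $A'$ and $Y$ through $\Gamma$. Put $W=A'\times E\Gamma$ and $W_\sigma=A'_\sigma\times E\Gamma$.

Since $\Gamma$ acts freely on the cells of $W$, the terms of $C_*(W)$ are projective among $B$-modules on which $G$ acts through $\Gamma$. The composite
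$$C_*(W)\to C_*(A')\to C_*(Y)\otimes I^\Gamma$$
therefore lifts, up to homotopy, to a chain map of $B$-modules $\nu:C_*(W)\to C_*(Y)$. Because $\varepsilon\lambda\theta=\varepsilon$, the map $\nu$ preserves augmentations.

*Realizing it on the 4-skeleton.* All maps below are equivariant and send the part over $\sigma$ into $Y_\sigma$. We construct them on one cell in each orbit, working in $Y_\sigma$ for the smallest $\sigma$ such that the cell lies in $W_\sigma$.

Since each $Y_\sigma$ is 2-connected, there is a cellular map $u:W^{(3)}\to Y$. For the same reason, we may change $\nu$ by a chain homotopy so that $\nu=u_\#$ in degrees at most 2. The Hurewicz theorem gives
$$\pi_3(Y_\sigma^{(3)})=Z_3(Y_\sigma),\qquad \pi_4(Y_\sigma^{(4)},Y_\sigma^{(3)})=C_4(Y_\sigma).$$
By the first equality, we can alter $u$ on 3-cells so that $u_\#=\nu$ in degree 3. By both equalities, we can then extend $u$ over $W^{(4)}$ with $u_\#=\nu$ in degree 4.

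*The last obstruction.* The obstruction to extending $u$ over the 5-cells is a cocycle $o$ with values in the $B$-module $\sigma\mapsto\pi_4(Y_\sigma)$. On a 5-cell $w$, its Hurewicz image is the class of $\nu(\partial w)=\partial\nu(w)$, which is zero. So $o$ takes values in
$$N(\sigma)=\ker\big(\pi_4(Y_\sigma)\to H_4(Y_\sigma)\big).$$
By Whitehead's exact sequence [Wh], $N(\sigma)$ is a quotient of $\pi_3(Y_\sigma)\otimes\mathbb Z/2$. Thus $N$ is torsion.

By Lemma 2(c), $o$ defines an element of $[C_*(A'),N[5]]$. Its pullback along $\bar f_\#$ is zero, by Lemmas 3(b) and 2(b). Apply Lemma 2(c) again. For all sufficiently large $\Gamma'$, the pullback of $o$ along the cellular map
$$\bar f\times\mathrm{pr}:A\times E\Gamma'\to A'\times E\Gamma$$
is a coboundary. After altering $u\circ(\bar f\times\mathrm{pr})$ on 4-cells by the corresponding cochain, we can extend it to a $G$-map
$$(A\times E\Gamma')^{(5)}\to Y$$
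that sends the part over $\sigma$ into $Y_\sigma$.

*Passing to a resolution.* Take $\Gamma'$ so large that $G$ acts on $A$ through it and $\ker(G\to\Gamma')\subset U$. Choose a resolution $\widehat A\to A$ on which $\Gamma'$ acts freely.

For each simplex $\tau$ of $A$, the complex $(\tau\times E\Gamma')^{(5)}$ is 4-connected. Since $\dim\widehat A\le5$, induction over cells gives a $G$-map $\widehat A\to(A\times E\Gamma')^{(5)}$ sending $\widehat A_\tau$ into $\tau\times E\Gamma'$. Compose it with the map to $Y$. Finally, subdivide $\widehat A$ and take an equivariant simplicial approximation. This still sends $\widehat A_\sigma$ into the subcomplex $Y_\sigma$.

**Conclusion.** Apply Step 2 twice, starting from $\widehat B$, to get a doubly thin map $\beta:K\to\widehat B$ with $K$ admissible. After subdividing $K$, apply Step 2 twice more to get a doubly thin map $Y\to K$ with $Y$ admissible. Let $\alpha$ be the composite $\widehat A\to Y\to K$ provided by Step 3. It is doubly thin by Lemma 3(a). Moreover $\pi_B\beta\alpha(\widehat A_\sigma)\subset\sigma$ for every simplex $\sigma$ of $B$, which is the carrier condition. ∎

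## 5. A densely ordered family of compacta

Let $T_k=2^{-k}\mathbb Z\cap[0,1]$. Choose open subgroups $U_0\supset U_1\supset\cdots$ of $G$ with trivial intersection. For $k\ge0$ and $s\in T_k$ we construct:

- a $G$-complex $K^k_s$, with a fixed compatible metric;
- a doubly thin *horizontal* map $K^k_s\to K^k_{s+2^{-k}}$, when $s<1$;
- a *vertical* map $\pi:K^{k+1}_s\to K^k_s$, which is a resolution.

Write $\varphi^k_{st}:K^k_s\to K^k_t$ for horizontal composites and $\pi_{jk}:K^k_s\to K^j_s$ for vertical composites. We require three properties.

(i) For $s\in T_k$, the stabilizers in $K^{k+1}_s$ lie in $U_k$.

(ii) For consecutive $s<t$ in $T_k$, the point $\pi\varphi^{k+1}_{st}(x)$ lies in the carrier of $\varphi^k_{st}\pi(x)$.

(iii) Every composite of horizontal and vertical maps starting at $K^k_s$, including the identity, sends each simplex to a set of diameter at most $4^{-k}$.

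Start with $K^0_0=K^0_1=$ a point. The identity map of a point is thin, with witness $\eta$, so it is doubly thin.

Given row $k$, we build row $k+1$ from right to left. First choose a resolution $K^{k+1}_1\to K^k_1$ satisfying (i), and subdivide it to satisfy (iii).

Suppose $s<t$ are consecutive in $T_k$ and $K^{k+1}_t$ has been built. Apply Proposition 5 with $\varphi=\varphi^k_{st}$ and $\widehat B=K^{k+1}_t$. Let $K^{k+1}_{(s+t)/2}$ be $K$, subdivided to satisfy (iii). Then let $K^{k+1}_s$ be the resulting $\widehat A$ for $U=U_k$, also subdivided to satisfy (iii).

At each subdivision, the composites named in (iii) are already defined and finite in number. Subdividing the source preserves resolutions and doubly thin maps. This completes the construction.

For dyadic $s\in[0,1]$ put
$$X_s=\varprojlim_k K^k_s,\qquad\text{with projections } p_k:X_s\to K^k_s .$$
This is a nonempty compactum, and $G$ acts freely on it by (i). Both $X_s$ and $X_s/G$ are inverse limits of polyhedra of dimension at most 5. So both have dimension at most 5.

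Let $s\le t$ lie in $T_k$, and let $\psi$ be any composite starting at $K^k_t$. Between $s$ and $t$ there are at most $2^k$ squares of type (ii). By (iii), in the uniform metric,
$$d\big(\psi\pi\varphi^{k+1}_{st},\ \psi\varphi^k_{st}\pi\big)\le2^k4^{-k}=2^{-k}.$$
Hence the uniform limits $p_j\varphi_{st}=\lim_k\pi_{jk}\varphi^k_{st}p_k$ define a $G$-map $\varphi_{st}:X_s\to X_t$. It satisfies
$$d\big(\psi p_k\varphi_{st},\ \psi\varphi^k_{st}p_k\big)\le2^{1-k}. \tag{2}$$
Taking $\psi=\pi_{jk}\varphi^k_{tu}$ in (2) and letting $k\to\infty$ gives $\varphi_{tu}\varphi_{st}=\varphi_{su}$.

**Lemma 6.**

(a) *Every free $G$-compactum $Z$ with $\dim Z/G\le5$ has a $G$-map to $X_0$.*

(b) *Every map from a compactum of dimension at most 4 to $X_0$ is null-homotopic.*

(c) *Let $a:Z\to X_s$ be a map from a compactum of dimension at most 4. Let $z\in Z$ and let $O$ be a neighbourhood of $a(z)$. Then $z$ has a neighbourhood $V$ such that $a|_V$ is null-homotopic in $O$.*

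*Proof.* We first prove an extension statement. Let $(Z,S)$ be as in Lemma 1 with $m=5$. Let $a:S\to X_s$ and $b_j:Z\to K^j_s$ be $G$-maps with $p_ja=b_j|_S$.

Lemma 1 gives successive $G$-maps $b_k:Z\to K^k_s$ extending $p_ka$, with $\pi b_{k+1}(z)$ in the carrier of $b_k(z)$. By (iii), for each $i$ the maps $\pi_{ik}b_k$ converge uniformly. Their limits define a $G$-map $a':Z\to X_s$ that extends $a$ and satisfies
$$d(p_ia',\pi_{ij}b_j)\le2\cdot4^{-j}\qquad(i\le j,\ s\in T_i). \tag{3}$$
As before, the same holds non-equivariantly when $\dim Z\le5$.

Since $K^0_0$ is a point, this gives (a). Applied to a cone, it gives (b).

For (c), choose $i$ and $\delta>0$ such that $O$ contains the $p_i$-preimage of the $2\delta$-ball about $p_ia(z)$. Choose $j\ge i$ with $2\cdot4^{-j}<\delta$. Take a contractible neighbourhood $W$ of $p_ja(z)$ that $\pi_{ij}$ maps into the $\delta$-ball. Take a closed neighbourhood $V$ of $z$ with $p_ja(V)\subset W$, and extend $p_ja|_V$ to $b_j:\operatorname{Cone}(V)\to W$. By (3), the resulting extension of $a|_V$ over the cone has image in $O$. ∎

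**Lemma 7.** *Let $s<t$. Let $S\subset X_s$ and $S'\subset X_t$ be closed, with $\varphi_{st}(S)\subset S'$. Then, in integral Čech cohomology,*
$$\varphi_{st}^*:\check H^q(X_t,S')\to\check H^q(X_s,S)$$
*is zero for $q\ge4$.*

*Proof.* By continuity of Čech cohomology, any given class comes from $\check H^q(K^j_t,V)$, for some $j$ and some closed neighbourhood $V$ of $p_j(S')$. For $k\ge j$, let $D_k\subset K^k_t$ be the subcomplex of simplices that $\pi_{jk}$ maps into $V$.

By (2) and (iii), for large $k$ we have $\varphi^k_{st}p_k(S)\subset D_k$. Also, for large $k$, the maps $p_j\varphi_{st}$ and $\pi_{jk}\varphi^k_{st}p_k$ are close enough to be homotopic as maps of pairs $(X_s,S)\to(K^j_t,V)$. The second map factors through
$$\varphi^k_{st}:\big(K^k_s,(\varphi^k_{st})^{-1}D_k\big)\to(K^k_t,D_k).$$
Since $\varphi^k_{st}$ is thin, it is zero on $H^q$ by Lemma 3(c). ∎

## 6. Proof of Theorem A

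**Making the family periodic.** Lemma 6(a) gives a $G$-map $\rho:X_1\to X_0$. For every dyadic $r\in\mathbb R$ put $\mathcal X_r=X_{r-\lfloor r\rfloor}$. Define $\Phi_{rr'}:\mathcal X_r\to\mathcal X_{r'}$ for $r\le r'$ as follows.

- Within an interval $[n,n+1)$, $n\in\mathbb Z$, use the maps $\varphi_{st}$.
- From $r$ to $\lfloor r\rfloor+1$, use $\rho\,\varphi_{r-\lfloor r\rfloor,1}$.
- In general, compose these.

Then $\Phi_{r'r''}\Phi_{rr'}=\Phi_{rr''}$, and the system is invariant under $r\mapsto r+1$.

**The space.** For real $s$ put
$$E_s=\varprojlim_{r>s}\mathcal X_r=\big\{(x_r)_{r>s}:\ \Phi_{rr'}x_r=x_{r'}\big\},$$
and let $E=\{(s,x):s\in\mathbb R,\ x\in E_s\}$.

Embed $E$ in $\mathbb R\times\prod_r\operatorname{Cone}(\mathcal X_r)$. The first coordinate is $s$. The $r$-th coordinate is the apex if $r\le s$, and otherwise is the point $x_r$ at distance $\min(1,r-s)$ from the apex. In this topology,
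$$(s_n,x^n)\to(s,x)\iff s_n\to s\ \text{ and }\ x^n_r\to x_r\ \text{ for every } r>s .$$

The image is closed, because the relations $\Phi_{rr'}x_r=x_{r'}$ pass to limits. So $E$ is a locally compact separable metrizable space, and the height function $h(s,x)=s$ is proper. The group $G$ acts continuously and freely on $E$, preserving $h$.

**Dimension.** As inverse limits, $E_s$ and $E_s/G$ have dimension at most 5. Let $S\subset E_s$ be closed, with image $S_r$ in $\mathcal X_r$. By continuity and Lemma 7,
$$\check H^q(E_s,S)=\varinjlim_{r\downarrow s}\check H^q(\mathcal X_r,S_r)=0\qquad(q\ge4).$$
Alexandroff's theorem says that integral cohomological dimension equals covering dimension for finite-dimensional compacta (see [Wa]). Therefore
$$\dim E_s\le3 .$$
Hurewicz's theorem on closed maps [En] bounds the dimension of the source by that of the target plus that of the fibres. Applied to the height functions on $E$ and $E/G$, it gives $\dim E\le4$ and $\dim E/G\le6$.

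**Local contractibility.** The description of convergence shows that the following maps are continuous:

- the forward flow $f_t(s,x)=(s+t,(x_r)_{r>s+t})$, jointly in $t\ge0$ and $(s,x)$;
- the coordinate $\mathrm{pr}_r:\{h<r\}\to\mathcal X_r$;
- the map $\iota_r:\mathcal X_r\to E_r$ given by $\iota_r(y)=(\Phi_{rr'}y)_{r'>r}$.

They are equivariant, and for $h(y)<r$ they satisfy
$$f_{r-h(y)}(y)=\iota_r\,\mathrm{pr}_r(y). \tag{4}$$

Let $x\in E$ have height $s$, and let $O$ be an open neighbourhood of $x$. Choose $\delta>0$ and a neighbourhood $V$ of $x$ with $f_t(V)\subset O$ for $0\le t\le2\delta$. Choose dyadic $q,r$ with $s<q<r<s+\delta$. Shrink $V$ so that $h(V)\subset(s-\delta,q)$, and define
$$\ell:V\to E_q,\qquad \ell(y)=f_{q-h(y)}(y).$$

By (4), flowing to height $r$ is a homotopy in $O$ from the inclusion of $V$ to the composite
$$V\xrightarrow{\ \ell\ }E_q\xrightarrow{\ \mathrm{pr}_r\ }\mathcal X_r\xrightarrow{\ \iota_r\ }E .$$
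Since $\dim E_q\le3$, Lemma 6(c) gives a neighbourhood $V'$ of $\ell(x)$ in $E_q$ on which $\mathrm{pr}_r$ is null-homotopic in $\iota_r^{-1}(O)$. So the neighbourhood $\ell^{-1}(V')$ of $x$ contracts in $O$. Thus $E$ is locally contractible, and hence is an ENR.

**Contractibility.** Any compact subset of $E$ flows into some level $E_q$. For an integer $r>q$ we have $\mathcal X_r=X_0$, so $\mathrm{pr}_r|_{E_q}$ is null-homotopic by Lemma 6(b). By (4), the compact set contracts in $E$. So $E$ is a weakly contractible ENR, and therefore contractible.

**The compact quotient.** Periodicity gives a homeomorphism of $E$ that commutes with $G$ and raises height by 1. It generates a free, proper and cocompact action of $\mathbb Z$. Put $M=E/\mathbb Z$.

The space $M$ is compact and locally homeomorphic to $E$, and $M/G$ is locally homeomorphic to $E/G$. The action of $G$ on $M$ is free, because $G$ acts freely on $E$ and preserves height. Since $E$ is contractible, height induces a $G$-invariant homotopy equivalence $\bar h:M\to\mathbb R/\mathbb Z$. This proves Theorem A. ∎

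## 7. Proofs of Theorems B and C

The next lemma is a variant of Ageev's universality theorem [A]. Recall that $LC^{m-1}$ means locally $(m-1)$-connected.

**Lemma 8.** *Let $Z$ be a free $G$-compactum with $\dim Z/G\le m$, and let $Y$ be a completely metrizable $LC^{m-1}$ $G$-space. Let $P\subset Z\times Y$ be open and invariant, with every slice $P_z$ $(m-1)$-connected. Then some $G$-map $Z\to Y$ has its graph in $P$.*

*Proof.* Such maps correspond to sections of $P/G\to Z/G$. This is an open surjection from a completely metrizable space, and its fibres are homeomorphic to the slices. By Michael's selection theorem [M, Theorem 1.2], such a map onto a compactum of dimension at most $m$ has a section if its fibres are $(m-1)$-connected and form an equi-$LC^{m-1}$ family.

To check the last condition, take a neighbourhood $V\times W\subset P$ of a point $(z,y)$. Choose a neighbourhood $W'\subset W$ of $y$ such that spheres of dimension less than $m$ in $W'$ contract in $W$. By freeness and compactness, there are neighbourhoods $V'\subset V$ of $z$ and $W''$ of $y$ such that $gW''\subset W'$ whenever $gV'\cap V'\ne\emptyset$.

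For $z'\in V'$, the image of $V'\times W''$ then meets the fibre over $Gz'$ inside the image of $\{z'\}\times W'$. Spheres of dimension less than $m$ there contract in the image of $\{z'\}\times W$, as required. ∎

**Proof of Theorem C.** By Lemma 8, every free $G$-compactum with finite-dimensional orbit space has a $G$-map to $E$.

(1) The image of a $G$-map $\mu^m\to E$ lies below some integer height $r$. Composing with $\mathrm{pr}_r$ gives a $G$-map $\mu^m\to X_0$. For $n\ge5$, the space $\mu^n$ is 4-connected and $LC^4$. Since $\dim X_0/G\le5$, Lemma 8 gives a $G$-map $X_0\to\mu^n$. The composite is the required map. Free actions with $\dim\mu^m/G=m$ exist by [Dr], so Ageev's conjecture fails.

(2) Suppose $H_t$ is a null-homotopy of an equivariant map $H_0:Z\to Z$. As observed in [CD], the formula
$$(1-t)z+tg\ \longmapsto\ gH_t(g^{-1}z)$$
defines a $G$-map $Z*G\to Z$.

For $Z=M$, take $H_0$ to be a composite of $G$-maps $M\to E\to M$. For $Z=E_0$, which has dimension at most 3, take
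$$E_0\xrightarrow{\ \mathrm{pr}_1\ }\mathcal X_1=\mathcal X_0\xrightarrow{\ \iota_0\ }E_0 .$$
This is null-homotopic by Lemma 6(b). ∎

**Proof of Theorem B.** Suppose the infinite group $G$ acts freely on a compact ENR $Y$. An element $g\ne1$ close to the identity is homotopic to the identity and has no fixed point. The Lefschetz theorem gives $\chi(Y)=0$.

For the converse, let a *model* of a space $K$ be a compact free $G$-ENR $Y$ with $\dim Y/G<\infty$, together with a $G$-invariant homotopy equivalence $q:Y\to K$.

Asimov [As] proved that a compact connected smooth manifold of dimension at least 4 and Euler characteristic zero has a round handle decomposition. Apply this to a smooth regular neighbourhood of $K$ in a Euclidean space of high dimension. It follows that, up to homotopy, $K$ is built from the empty set by finitely many attachments
$$K'\ \rightsquigarrow\ K'\cup_a(S^1\times D^i),\qquad a:S^1\times\partial D^i\to K'.$$
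So it suffices to extend a model $q:Y\to K'$ across one such attachment. Replacing $K'$ by a homotopy equivalent space, we may assume it is open in some $\mathbb R^d$.

Put $Z=M\times\partial D^i$ and $b=a\circ(\bar h\times\mathrm{id}):Z\to K'$. Let $\Omega$ be the Banach space of paths in $\mathbb R^d$ vanishing at both ends, with the trivial $G$-action. The set
$$P=\big\{(z,y,\gamma)\in Z\times Y\times\Omega:\ (1-t)q(y)+tb(z)+\gamma(t)\in K'\ \text{ for all } t\in[0,1]\big\}$$
is open and invariant. Its slices are homotopy fibres of $q$, so they are weakly contractible. Lemma 8 gives a $G$-map $\tilde b:Z\to Y$ together with a $G$-invariant homotopy $q\tilde b\simeq b$.

Put $Y'=Y\cup_{\tilde b}(M\times D^i)$. By the Borsuk–Whitehead adjunction theorem [Hu], $Y'$ is a compact absolute neighbourhood retract. The action on $Y'$ is free, and $Y'$ and $Y'/G$ are finite-dimensional by the sum theorem.

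Using the homotopy on a collar, the maps $q$ and $\bar h\times\mathrm{id}$ combine to an invariant map $Y'\to K'\cup_a(S^1\times D^i)$. It is a homotopy equivalence by the gluing lemma. So $Y'$ is the required model. ∎

We do not know whether the bound 4 in Theorem A or the bound $n\ge5$ in Theorem C is optimal.

## References

[A] S. M. Ageev, *Classifying spaces for free actions, and the Hilbert–Smith conjecture*, Russian Acad. Sci. Sb. Math. 75 (1993).

[As] D. Asimov, *Round handles and non-singular Morse–Smale flows*, Ann. of Math. 102 (1975).

[BDH] P. F. Baum, L. Dąbrowski, P. M. Hajac, *Noncommutative Borsuk–Ulam-type conjectures*, Banach Center Publ. 106 (2015).

[CD] A. Chirvasitu, A. Dąbrowski, *Nullhomotopic equivariant shifts and Borsuk-Ulam-compatible compact abelian groups*, arXiv:2610.10111.

[CDT] A. Chirvasitu, L. Dąbrowski, M. Tobolski, *The weak Hilbert-Smith conjecture from a Borsuk-Ulam-type conjecture*, arXiv:1612.09567.

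[Do] A. Dold, *Lectures on Algebraic Topology*, Springer, 1972.

[Dr] A. N. Dranishnikov, *On free actions of zero-dimensional compact groups*, Math. USSR-Izv. 32 (1989).

[Ed] R. D. Edwards, *Cantor groups, their classifying spaces, and their actions on ENRs*, unpublished lectures. Cited from memory; no proof here depends on it.

[En] R. Engelking, *Dimension Theory*, North-Holland, 1978.

[Hu] S.-T. Hu, *Theory of Retracts*, Wayne State University Press, 1965.

[M] E. Michael, *Continuous selections II*, Ann. of Math. 64 (1956).

[O] OpenAI, *The Hilbert–Smith conjecture in every finite dimension*, preprint, September 2026, github.com/openai/math.

[P] J. Pardon, *The Hilbert–Smith conjecture for three-manifolds*, J. Amer. Math. Soc. 26 (2013).

[RW] F. Raymond, R. F. Williams, *Examples of p-adic transformation groups*, Ann. of Math. 78 (1963).

[S] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

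[Wa] J. J. Walsh, *Dimension, cohomological dimension, and cell-like mappings*, in Lecture Notes in Math. 870, Springer, 1981.

[Wh] J. H. C. Whitehead, *A certain exact sequence*, Ann. of Math. 52 (1950).
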